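\documentclass[10pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm,esint}
\def\R{\mathbb{R}}
\def\H{\mathcal{H}}
\def\E{\mathcal{E}}
\def\A{\mathbb{A}}
\def\P{\mathcal{P}}
\def\X{\mathcal{X}}
\def\spt{\operatorname{spt}}
\def\Reg{\operatorname{Reg}}
\def\pf{\noindent\textsl{Proof:} }
\newtheorem{lem}{Lemma}
\newtheorem{prop}{Proposition}
\newtheorem{cor}{Corollary}
\newtheorem{thm}{Theorem}
\newtheorem{definition}{Definition}

\begin{document}
\title{Almost Everywhere Regularity for the Free Boundary of Strongly Coupled Vectorial Bernoulli Problems.}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $u:D\subset\R^n\to\R^N$ minimize
$$\int_D f(\nabla u)+\chi_{\{u\ne0\}}\,dx,$$
where $f$ is convex with $p$-growth. No diagonal structure is assumed, so anisotropic linear elasticity and the $p$-Laplace system are included. We prove that flat free boundaries are smooth, and that the free boundary is smooth near $\H^{n-1}$-almost every point where it has a measure theoretic normal. If $f$ is invariant under isometries of the target, then $\{u\neq0\}$ also has locally finite perimeter, and its essential boundary is smooth outside an $\H^{n-1}$-null set.
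\end{abstract}

\section{Introduction.}

We study local minimizers $u\in W^{1,p}_{loc}(D;\R^N)$, with $D\subset\R^n$ open and $n\ge2$, of
$$J(u,D)=\int_D f(\nabla u)+\chi_{\{u\ne0\}}\,dx .$$
This means that $J(u,B)\le J(v,B)$ for all balls $B\Subset D$ and all $v\in u+W^{1,p}_0(B)$. Throughout, $1<p<\infty$, the integrand $f\in C^1(\R^{N\times n})$ is $C^\infty$ away from the origin, $f(0)=0$, $Df(0)=0$, and for some $\lambda>0$ and all $\xi\neq0$
\begin{equation}\label{H}
D^2f(\xi)\ge\lambda|\xi|^{p-2}I,\qquad |D^2f(\xi)|+|\xi||D^3f(\xi)|\le\lambda^{-1}|\xi|^{p-2}.
\end{equation}
Examples are $|\xi|^p$, $|\xi|^2+|\xi^T\xi|$ and all positive definite quadratic forms. Any elastic energy that is a positive definite quadratic form in the symmetric gradient is also covered. It becomes positive definite on all matrices when we add a small multiple of the null Lagrangian $(\operatorname{tr}\xi)^2-\operatorname{tr}(\xi^2)$, and this does not change the minimizers.

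Let $\Omega=\{u\ne0\}$. The free boundary $\Gamma$ is the set of $x\in D$ such that $0<|\Omega\cap B_r(x)|<|B_r|$ for all small $r$. We write $\Gamma^*$ for the set of points where $(\Omega-x)/r$ converges locally in measure to a half-space as $r\to0$. A point of $\Gamma$ is \emph{regular} if, in some neighborhood, $\Gamma$ is a $C^\infty$ graph, $u=0$ on one side, $u$ is non-zero and $C^\infty$ up to $\Gamma$ on the other side, and the Bernoulli condition
$$\Theta(\nabla u):=Df(\nabla u):\nabla u-f(\nabla u)=1$$
holds on $\Gamma$. The set $\Reg$ of regular points is relatively open in $\Gamma$ and contained in $\Gamma^*$.

For scalar $u\ge0$, almost everywhere regularity goes back to Alt and Caffarelli \cite{AC}; see \cite{ACF,DP,DNY} for quasilinear equations. For vector valued $u$ the theory has been developed for $f=|\xi|^2$ in \cite{CSY,KL,MTV,DT}, and for $f=\sum_i|\xi^i|^p$ in \cite{FS}. In these works every component of $u$ solves a scalar equation, and comparison arguments are essential. They are not available when the components are coupled in the principal part. In that case we know of no Weiss monotonicity formula in general, and minimizers of uniformly convex integrals need not even be Lipschitz \cite{SY}.

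To our knowledge the regularity of $\Gamma$ has been open for such systems, even near flat points and even for the Lam\'e system, whose shape optimization is studied in \cite{HLP}. The closest result is that of Lamboley and Nahon \cite{LN}, who treat a fourth order problem in the plane by means of a monotonicity formula. We have not seen the recent preprint \cite{N}, whose title refers to the optimal regularity of solutions. No regularity of that kind is used here.

We follow the strategy that Andersson \cite{A} introduced for the $p$-harmonic obstacle problem. Its first half is an improvement of flatness by linearization, in which the main task is to exclude concentration of energy along the free boundary. Our measure of flatness is
\begin{equation}\label{tilt}
\fint_{B_r}\chi_\Omega\,\big(f(\nabla u)-f(M)-Df(M):(\nabla u-M)\big)\,dx,
\end{equation}
where $M$ has rank one and $\Theta(M)=1$. The point is that $u$ minimizes (\ref{tilt}) for every such $M$. We exclude concentration by a Lipschitz approximation in the manner of \cite{SS,AF87}, carried out in the hodograph variables of \cite{KN}.

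The second half shows that (\ref{tilt}) is small at some scale near almost every point of $\Gamma^*$. Solutions supported in a half-space cannot be classified for general $f$ by the usual estimates. As in \cite{A}, which builds on \cite{DS}, we use a Carleson measure to show that such a solution has a one dimensional blow-up, and this suffices almost everywhere. We also need a new growth estimate, Lemma \ref{growth}, to know that blow-ups exist.

The result is the following.

\medskip
\noindent{\bf Theorem \ref{main}.} {\sl Let $u$ be a minimizer of $J$.
\begin{enumerate}
\item $\H^{n-1}(\Gamma^*\setminus\Reg)=0$.
\item If $f$ is a quadratic form or $f=|\xi|^p$, then $\Gamma^*=\Reg$.
\item Suppose that $f(\xi)$ is unchanged when any row of $\xi$ changes sign. Then $\Omega$ has locally finite perimeter, $\Reg$ is dense in $\Gamma$, and $\Omega$ has density one at $\H^{n-1}$-almost every point of $\Gamma\setminus\Reg$.
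\end{enumerate}}

The statement that flat free boundaries are smooth is Corollary \ref{epsreg}. It holds for every $f$ satisfying (\ref{H}).

Part 3 applies whenever $f(O\xi)=f(\xi)$ for all $O\in O(N)$. Points of density one are the two-phase points, which are set aside also when $f=|\xi|^2$ \cite{MTV}, and we do not study them. Part 3 does not apply to elasticity. There we prove that $\Gamma^*$ is open and smooth, but we do not prove finite perimeter, and so we obtain no bound on the size of $\Gamma\setminus\Gamma^*$.

Section \ref{s2} collects basic estimates, and Section \ref{s3} constructs blow-ups. Sections \ref{s4} and \ref{s5} produce a one dimensional blow-up. Section \ref{s6} contains the linearization, and Section \ref{s7} the improvement of flatness and the proof of the theorem.

\subsection{Notation.}
\begin{enumerate}
\item $x=(x',x_n)$, $\nabla'=(\partial_1,\dots,\partial_{n-1})$, $B_r^+=B_r\cap\{x_n>0\}$. The essential support of $u$ is $\spt u$. Constants depend only on $n$, $N$ and $f$ unless stated otherwise.
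\item $u_{x,r}(y)=u(x+ry)/r$. This is a minimizer when $u$ is.
\item $V(\xi)=|\xi|^{(p-2)/2}\xi$ and $f_A(\xi)=f(\xi)-f(A)-Df(A):(\xi-A)$. It is a standard consequence of (\ref{H}) that
\begin{equation}\label{V}
f_A(\xi)\asymp(|\xi|+|A|)^{p-2}|\xi-A|^2\asymp|V(\xi)-V(A)|^2 .
\end{equation}
In particular $f(\xi)\asymp|\xi|^p$ and $\Theta(A)=f_A(0)\asymp|A|^p$.
\item $\P$ is the compact set of pairs $(a,\nu)\in\R^N\times S^{n-1}$ with $\Theta(a\otimes\nu)=1$. To a pair we associate $M=a\otimes\nu$ and the \emph{half-space solution} $U(x)=a(x\cdot\nu)_+$.
\item Coordinates are \emph{normalized} for $(a,\nu)$ if $\nu=e_n$ and $a=(|a|,0,\dots,0)$. Normalizing replaces $f$ by $f(O\,\cdot\,R)$ with $O$, $R$ orthogonal. When we normalize along a sequence, we pass to a subsequence on which the pairs and these matrices converge, and we keep writing $f$. Lemmas \ref{compact} and \ref{strip} apply to such sequences, as one sees by undoing the rotations.
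\end{enumerate}

\section{Basic estimates and known results.}\label{s2}

\begin{lem}\label{nondeg}
Let $u$ be a minimizer and $B_t(x)\Subset D$.
\begin{enumerate}
\item $J(u,B_s(x))\le C(t-s)^{-p}\int_{B_t(x)}|u|^p$ for $s<t$.
\item There is $c_0>0$ such that $\int_{B_t(x)}|u|^p\le c_0t^{n+p}$ implies $u=0$ in $B_{t/2}(x)$.
\item $\Omega$ does not have density zero at any point of $\spt u$.
\end{enumerate}
\end{lem}
\pf Take $x=0$. Let $s\le s'<t'\le t$, and let $\phi$ be a cut-off function between $B_{s'}$ and $B_{t'}$. Comparing $u$ with $(1-\phi)u$ gives
$$J(u,B_{s'})\le CJ(u,B_{t'}\setminus B_{s'})+C(t'-s')^{-p}\int_{B_t}|u|^p.$$
Hole filling and the iteration lemma \cite[Lemma 6.1]{G} give 1.

Compactly supported functions satisfy $\|g\|_p\le C|\{g\ne0\}|^{1/n}\|\nabla g\|_p$. Applying this to a cut-off of $u$ and using 1, we get
\begin{equation}\label{FK}
\int_{B_s}|u|^p\le C|\Omega\cap B_{(s+t)/2}|^{p/n}(t-s)^{-p}\int_{B_t}|u|^p .
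\end{equation}
For 2, scale to $t=1$ and let $m_k$ be the integral of $|u|^p$ over the ball of radius $\frac12+2^{-k-1}$. We bound the measure in (\ref{FK}) by 1 and obtain $m_{k+1}\le C^{k+1}m_k^{1+p/n}$. Hence $m_k\to0$ if $m_0$ is small.

At a point of density zero, (\ref{FK}) with $s=t/2$ shows that $t^{-n-p}\int_{B_t}|u|^p\to0$ along dyadic radii. So 3 follows from 2. \qed

\medskip
We call $h$ \emph{$f$-harmonic} if it minimizes $\int f(\nabla h)$ for its own boundary values. Let $u$ be a minimizer of $J$, and let $h$ be the $f$-harmonic function with $h=u$ on $\partial B$. The Euler-Lagrange equation of $h$ and the inequality $J(u,B)\le J(h,B)$ give $\int_Bf_{\nabla h}(\nabla u)\le|B\setminus\Omega|$. Therefore
\begin{equation}\label{repl}
\int_B|V(\nabla u)-V(\nabla h)|^2\le C|B\setminus\Omega|,\qquad \int_B|\nabla h|^p\le C\int_B|\nabla u|^p .
\end{equation}

\begin{lem}\label{dq}
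If $h$ is $f$-harmonic in $B_1$, then $\int_{B_{3/4}}|\nabla V(\nabla h)|^2\le C\int_{B_1}|\nabla h|^p$. If $h$ is $f$-harmonic in $B_1^+$ and vanishes on $\{x_n=0\}$, the same holds on half-balls for $\nabla'V(\nabla h)$.
\end{lem}
\pf Let $e$ be a unit vector, with $e\perp e_n$ in the second case. Let $\phi\in C_c^\infty(B_{7/8})$ equal one near $\overline{B_{3/4}}$, and put $\Psi_s(x)=x+s\phi(x)e$. With $A_s=\nabla\Psi_s\circ\Psi_s^{-1}$,
$$I(s):=\int f(\nabla(h\circ\Psi_s))=\int \frac{f(\nabla h\,A_s)}{\det A_s}.$$
By (\ref{H}), $|I''(s)|\le C\int|\nabla h|^p$ for small $s$, and $I$ has a minimum at $0$. By the Euler-Lagrange equation,
$$\int f_{\nabla h}(\nabla(h\circ\Psi_s))=I(s)-I(0)\le Cs^2\int|\nabla h|^p .$$
In view of (\ref{V}) this bounds the difference quotients of $V(\nabla h)$ in the direction $e$. \qed

\medskip
Let $\Phi(h;y,\rho)$ be the mean square oscillation of $V(\nabla h)$ over $B_\rho(y)$. We use the interior excess decay for systems in the following form \cite[Theorem 1.1 and Section 6]{DLSV}. There is $\delta_0>0$ such that, for $h$ $f$-harmonic in $B_\rho(y)$,
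\begin{equation}\label{int}
\Phi(h;y,\rho)\le\delta_0\fint_{B_\rho(y)}|\nabla h|^p\quad\Longrightarrow\quad\Phi(h;y,s)\le C\,\frac s\rho\,\Phi(h;y,\rho)\ \text{ for }s<\rho.
\end{equation}

\begin{lem}\label{holes}
There is $\epsilon_1>0$ with the following property. Let $u$ be a minimizer in $B_1$ and $(a,\nu)\in\P$. If
$$\fint_{B_1}|V(\nabla u)-V(M)|^2\le\epsilon_1\quad\text{and}\quad\Big|\fint_{B_1}u\Big|^p\ge\frac1{\epsilon_1},$$
then $u$ is continuous and has no zeros in $B_{1/2}$.
\end{lem}
\pf Fix $y\in B_{1/2}$ and put $\rho_k=\tau^k/4$. We show by induction that $\Phi(u;y,\rho_k)\le C_1\epsilon_1\tau^{k/2}$, where first $\tau$, then $C_1$, and then $\epsilon_1$ are chosen.

Assume this up to $k$. The means of $V(\nabla u)$ over the balls $B_{\rho_i}(y)$, $i\le k$, are then within $C(\tau,C_1)\sqrt{\epsilon_1}$ of $V(M)$. So the means of $|\nabla u|^p$ lie between two universal positive constants. By Poincar\'e's inequality the means of $u$ stay within $C(\tau)$ of $\fint_{B_1}u$, and Chebyshev's inequality gives
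$$|B_{\rho_k}(y)\setminus\Omega|\le C\epsilon_1\rho_k^{n+p}.$$
We apply (\ref{repl}) and (\ref{int}) to the $f$-harmonic replacement in $B_{\rho_k}(y)$ and obtain
$$\Phi(u;y,\rho_{k+1})\le C\tau\,\Phi(u;y,\rho_k)+C\tau^{-n}\epsilon_1\rho_k^p .$$
This closes the induction if $C\tau\le\tau^{1/2}/2$ and $C_1$ is large.

It follows that $|\nabla u|\le C$ in $B_{1/2}$. Since the mean of $u$ is large, $u$ cannot vanish there. \qed

\subsection{The linearized problem.}

In normalized coordinates put $\A=D^2f(M)$. Let $\X$ consist of the $H^1$ maps on a half-ball whose components $v^2,\dots,v^N$ vanish on $\{x_n=0\}$. We say that $v\in\X$ \emph{solves the linearized problem} if $\int\A\nabla v:\nabla\varphi=0$ for all $\varphi\in\X$ that vanish near the curved part of the boundary.

\begin{lem}\label{lin}
If $v$ solves the linearized problem in $B_1^+$, then $v$ is smooth in $\overline{B_{1/2}^+}$, and $|\nabla v|+|\nabla^2v|\le C\|\nabla v\|_{L^2(B_1^+)}$ there. Moreover $P=\nabla v(0)$ satisfies
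$$P=b\otimes e_n+a\otimes\tau\quad\text{for some }b\in\R^N,\ \tau\perp e_n,\qquad \A P:M=0 .$$
\end{lem}
\pf Tangential difference quotients of $v$ are solutions. Since $\A$ is positive definite, Caccioppoli's inequality bounds all tangential derivatives of $\nabla v$ in $L^2$. The system expresses $\partial_n^2v$ through the other second derivatives, so all derivatives are bounded. The form of $P$ comes from the boundary condition on $v^2,\dots,v^N$. The identity $\A P:M=0$ is the natural boundary condition for $v^1$. \qed

\section{Blow-ups.}\label{s3}

\begin{lem}\label{compact}
Let $u_j$ be minimizers in $D$, bounded in $L^p_{loc}$. Then a subsequence converges in $W^{1,p}_{loc}$ to a minimizer $u$, and $\chi_{\Omega_j}\to\chi_\Omega$ in $L^1_{loc}$. If $x_j\in\spt u_j$ and $x_j\to x\in D$, then $x\in\spt u$.
\end{lem}
\pf By Lemma \ref{nondeg} we may assume that $u_j\to u$ weakly in $W^{1,p}_{loc}$, in $L^p_{loc}$ and almost everywhere, and that $|\nabla u_j|^pdx$ converges to a measure $\mu$.

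Let $B_t\Subset D$ be a ball with $\mu(\partial B_t)=0$, and let $v=u$ outside $B_t$. Compare $u_j$ with $\phi v+(1-\phi)u_j$, where $\phi$ is a cut-off function between $B_t$ and $B_{t+\sigma}$. Letting $j\to\infty$ and then $\sigma\to0$ gives $\limsup J(u_j,B_t)\le J(v,B_t)$.

Both terms of $J$ are lower semicontinuous, so $u$ is a minimizer. The choice $v=u$ shows that each term converges. Thus $\int_{B_t}f_{\nabla u}(\nabla u_j)\to0$, which is strong convergence by (\ref{V}). Also $|\Omega_j\cap B_t|\to|\Omega\cap B_t|$, while $\liminf\chi_{\Omega_j}\ge\chi_\Omega$ almost everywhere. This gives the convergence of $\chi_{\Omega_j}$. The last assertion follows from part 2 of Lemma \ref{nondeg}. \qed

\begin{lem}\label{strip}
Suppose that minimizers $u_j$ converge in $L^p_{loc}(D)$ to $a(x_n-c)_+$, where $(a,e_n)\in\P$. Let $L\subset D$ be compact and $\sigma>0$. For large $j$, the map $u_j$ vanishes near $L\cap\{x_n\le c-\sigma\}$, and it is continuous and non-zero near $L\cap\{x_n\ge c+\sigma\}$.
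\end{lem}
\pf The first claim is part of Lemma \ref{compact}. For the second, fix $\rho$ much smaller than $\sigma\epsilon_1^{1/p}$. By strong convergence, Lemma \ref{holes} applies to $(u_j)_{y,\rho}$ for large $j$, at finitely many points $y$ such that the balls $B_{\rho/2}(y)$ cover the set in question. \qed

\medskip
We next divide $\Gamma^*$ into uniformly flat pieces. Let $\eta>0$ be a small constant, to be fixed in Lemma \ref{growth}. Given a unit vector $\nu$, a radius $r_0$ and a point $x_0$ with $B_{2r_0}(x_0)\subset D$, let $K$ be the compact set of $x\in\overline{B_{r_0/8}(x_0)}$ such that
\begin{equation}\label{piece}
\big|B_r(x)\cap\big(\Omega\,\triangle\,\{y:(y-x)\cdot\nu>0\}\big)\big|\le\eta r^n\quad\text{for all }r\le r_0 .
\end{equation}
We call $K$ a \emph{piece}. Countably many pieces cover $\Gamma^*$. For $x,y\in K$, comparing the two half-spaces in $B_{|x-y|}(x)$ gives $|(x-y)\cdot\nu|\le C\eta|x-y|$. So $K$ lies in a Lipschitz graph over $\nu^\perp$ with constant $C\eta$.

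\begin{lem}\label{growth}
For $\H^{n-1}$-almost every $x\in\Gamma^*$,
\begin{equation}\label{liminf}
\liminf_{r\to0}\fint_{B_r(x)}|\nabla u|^p<\infty .
\end{equation}
\end{lem}
\pf Let $K$ be a piece with $\nu=e_n$, and let $x\in K$, $r\le r_0$ and $\rho\le1/24$. Put
$$S=B_{r/2}(x)\cap\{|y_n-x_n|<2\rho r\},\qquad S'=S-4\rho re_n .$$
Let $W=V(\nabla h)$, where $h$ is the $f$-harmonic replacement of $u$ in $B_r(x)$. Integration along vertical lines and Lemma \ref{dq} give
$$\int_S|W|^2\le2\int_{S'}|W|^2+C\rho^2\int_{B_r(x)}|\nabla u|^p .$$
On $S'\setminus\Omega$ we have $V(\nabla u)=0$, so this set contributes at most $Cr^n$, by (\ref{repl}). The set $S'\cap\Omega$ has measure at most $\eta r^n$, by (\ref{piece}). By Lemma \ref{dq} and the embedding $H^1\subset L^{2n/(n-1)}$, it contributes at most $C\eta^{1/n}\int_{B_r(x)}|\nabla u|^p$. Using (\ref{repl}) once more,
\begin{equation}\label{slab}
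\int_S|\nabla u|^p\le C(\rho^2+\eta^{1/n})\int_{B_r(x)}|\nabla u|^p+Cr^n .
\end{equation}

Let $K_r$ be the $r$-neighborhood of $K$, and let $I(r)=r^{-1}\int_{K_r}|\nabla u|^p$. A maximal $r/4$-separated subset of $K$ has at most $C_Kr^{1-n}$ points. The balls of radius $r$ around them have bounded overlap, and the corresponding sets $S$ cover $K_{\rho r}$ if $C\eta\le\rho$. Summing (\ref{slab}) gives
$$I(\rho r)\le C(\rho+\eta^{1/n}\rho^{-1})I(r)+C_K\rho^{-1}.$$
We fix $\rho$ and then $\eta$ so that the factor in front of $I(r)$ is at most $1/2$. Then $I(\rho^kr_0)$ is bounded in $k$.

Since $K$ lies in a Lipschitz graph, Fubini's theorem gives
$$\int_K\fint_{B_r(x)}|\nabla u|^p\,dy\,d\H^{n-1}(x)\le CI(r).$$
Fatou's lemma finishes the proof. \qed

\medskip
Suppose that $x\in\Gamma^*$ satisfies (\ref{liminf}). Since $u_{x,r}$ vanishes on a fixed portion of $B_1$, a sequence $u_{x,r_j}$ is bounded in $W^{1,p}(B_1)$. By Lemma \ref{compact} a subsequence converges to a minimizer $u^0\in W^{1,p}(B_1)$, and $\{u^0\neq0\}$ is a half-ball up to a null set. We call $u^0$ a \emph{blow-up} of $u$ at $x$.

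\section{A Carleson measure.}\label{s4}

The next lemma is a variant of the Carleson measure lemma of \cite{A}.

\begin{lem}\label{carleson}
Let $0\le q\in L^1(B_{3/4}^+)$. For $y\in B_{1/2}\cap\{x_n=0\}$ put
$$\mathcal C(y,t)=t^{2-n}\int_{B_t^+(y)}q .$$
Then $\mathcal C(y,t)\to0$ as $t\to0$, for $\H^{n-1}$-almost every $y$.
\end{lem}
\pf A given point belongs to $B_t^+(y)$ only for $y$ in a set of measure at most $Ct^{n-1}$. Hence
$$\int\!\!\int_0^{1/4}\mathcal C(y,t)\,\frac{dt}t\,dy\le C\int q\,dx\int_0^{1/4}t^{2-n}\,t^{n-1}\,\frac{dt}{t}<\infty .$$
So the inner integral on the left is finite for almost every $y$. Since $\mathcal C(y,t)\le2^{n-2}\mathcal C(y,s)$ for $t\le s\le2t$, the claim follows. \qed

\section{Blow-ups of solutions supported in a half-space.}\label{s5}

\begin{prop}\label{oneD}
Let $u\in W^{1,p}(B_1)$ be a minimizer with $\Omega=B_1^+$ up to a null set. Then, at almost every $y\in B_{1/2}\cap\{x_n=0\}$, some blow-up of $u$ is a half-space solution.
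\end{prop}
\pf Perturbations supported in $B_1^+$ cannot increase $|\Omega|$, so $u$ is $f$-harmonic in $B_1^+$. By Lemma \ref{dq}, the function $q=|\nabla'V(\nabla u)|^2$ is integrable on $B_{3/4}^+$. Every point of the flat boundary belongs to $\Gamma^*$. So almost every $y$ satisfies both (\ref{liminf}) and the conclusion of Lemma \ref{carleson}.

Let $u^1$ be a blow-up at such a point. Since
$$\int_{B_1^+}|\nabla'V(\nabla u_{y,t})|^2=\mathcal C(y,t)\to0,$$
the gradient $\nabla u^1$ depends only on $x_n$ in $B_1^+$. The same is true in $B_1$, because $u^1=0$ in the lower half. Thus $\nabla'u^1$ has zero gradient in $B_1$. It vanishes in the lower half, so it vanishes everywhere, and $u^1=u^1(x_n)$.

The Euler-Lagrange equation says that $Df(\partial_nu^1\otimes e_n)e_n$ is constant in $B_1^+$. By strict convexity, $u^1=a(x_n)_+$ for some $a\in\R^N$. The inner variation of $J$ along $\zeta e_n$, with $\zeta\in C_c^\infty(B_1)$, gives
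$$\big(1-\Theta(a\otimes e_n)\big)\int_{B_1^+}\partial_n\zeta=0 .$$
Therefore $(a,e_n)\in\P$. \qed

\begin{prop}\label{every}
If $f$ is a quadratic form or $f=|\xi|^p$, then every point of $\Gamma^*$ has a blow-up that is a half-space solution.
\end{prop}
\pf For these $f$ there is $\beta>0$ such that $f$-harmonic functions satisfy
\begin{equation}\label{c1a}
\operatorname*{osc}_{B_{\rho r}}V(\nabla h)\le C\rho^\beta\Big(\fint_{B_r}|\nabla h|^p\Big)^{1/2},\qquad\rho\le\tfrac12 .
\end{equation}
The same estimate holds in half-balls if $h$ vanishes on the flat part. This is classical for linear systems. For $|\xi|^p$ see \cite{U,AF89}, and use odd reflection at the boundary.

Let $0\in\Gamma^*$ and $m(r)=\fint_{B_r}|\nabla u|^p$. Let $h$ be the $f$-harmonic replacement of $u$ in $B_r$. For small $r$ we have $\nabla u=0$ on at least a quarter of $B_{\rho r}$, so (\ref{repl}) gives $\inf_{B_{\rho r}}|V(\nabla h)|^2\le C\rho^{-n}$. Then (\ref{c1a}) and (\ref{repl}) give
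$$m(\rho r)\le C\rho^{2\beta}m(r)+C\rho^{-n}.$$
Taking $\rho$ small, we see that $m$ is bounded near $0$.

Hence a sequence $u_{0,r_j}$ converges in $\R^n$ to a minimizer $u^0$ for which $\{u^0\neq0\}$ is a half-space and $\fint_{B_R}|\nabla u^0|^p$ is bounded in $R$. The boundary version of (\ref{c1a}), with $r\to\infty$, shows that $\nabla u^0$ is constant in the half-space. We conclude by the inner variation used in Proposition \ref{oneD}. \qed

\section{Linearization.}\label{s6}

For $(a,\nu)\in\P$ define the \emph{excess}
$$\E_M(u,B)=\int_{B\cap\Omega}f_M(\nabla u).$$
Since $\Theta(M)=1$, and $\nabla u=0$ almost everywhere outside $\Omega$,
$$f(\nabla u)+\chi_\Omega=\chi_\Omega f_M(\nabla u)+Df(M):\nabla u .$$
The last term is a null Lagrangian. Hence \emph{minimizers of $J$ are minimizers of $\E_M$}. By (\ref{V}) we also have $|\xi|^p\le C(1+f_M(\xi))$.

In this section the coordinates are normalized. We write $w=u^1/|a|$ and $z=(u^2,\dots,u^N)$.

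Suppose that $u$ has zero excess in a ball or in $\R^n$, and that it vanishes on a set of positive measure. Then $\nabla u=M\chi_\Omega$. So $u$ is a Lipschitz function of $x_n$, with derivative $a$ wherever $u\neq0$. Its zero set is therefore an interval, and
\begin{equation}\label{zero}
u=a(x_n-c_1)_+-a(c_2-x_n)_+,\qquad-\infty\le c_2<c_1\le\infty .
\end{equation}

We first describe $u$ at points where the excess is small at all scales.

\begin{lem}\label{good}
For every $\kappa>0$ there is $\delta\in(0,1)$ with the following property. Let $u$ be a minimizer in $B_8$ with $\|u-U\|_{L^p(B_8)}\le\delta$. Let $G$ be the set of Lebesgue points $x\in B_3$ of $u$ at which $\Omega$ has density one and
$$\E_M(u,B_r(x))\le\delta r^n\quad\text{for all }r\le1 .$$
Then, for $x,y\in G$ and $r\le1$:
\begin{enumerate}
\item[(i)] $w(x)>0$ and $|z(x)|\le\kappa w(x)$;
\item[(ii)] $|u(x)-u(y)-M(x-y)|\le\kappa|x-y|$;
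\item[(iii)] $|\{\zeta\in B_r(x):\zeta_n>x_n-w(x)\}\setminus\Omega|\le\kappa r^n$.
\end{enumerate}
\end{lem}
\pf For $x\in G$ we have $\fint_{B_r(x)}|\nabla u|^p\le C$ for all $r\le1$. Summing Poincar\'e's inequality over dyadic radii gives
\begin{equation}\label{point}
\fint_{B_r(x)}|u-u(x)|^p\le Cr^p .
\end{equation}
Consequently, if minimizers or their rescalings converge in $L^p$ to a continuous function, then their values at points of $G$ converge as well. Note also that $G\subset\spt u$.

We argue by contradiction, with $\delta_j\to0$, $u_j\to U$ and $x_j\in G_j$, and we pass to subsequences freely. Let $d_j$ be the largest depth $(x_j-y)_n$ of a point $y\in\spt u_j\cap\overline{B_7}$ in the cone $|y'-x_j'|\le(x_j-y)_n$. It is positive because $\Omega_j$ has density one at $x_j$.

Let $r_j\to0$ and $b_j=u_j(x_j)/r_j$. By (\ref{point}), the maps $(u_j)_{x_j,r_j}-b_j$ are bounded in $W^{1,p}_{loc}(\R^n)$. We make two observations.

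(A) If $|b_j|\to\infty$, then the rescaled zero sets tend to zero locally in measure. Since the excess tends to zero, $(u_j)_{x_j,r_j}-b_j\to My$.

(B) If $d_j/r_j\to t<\infty$, then $(u_j)_{x_j,r_j}\to a(y_n+t)_+$ and $b_j\to ta$. Indeed, locally the rescalings vanish in the part of the cone below depth $t+o(1)$. So $b_j$ is bounded, and the limit has the form (\ref{zero}) with $c_2=-\infty$ and $c_1\ge-t$. The points that realize $d_j$ converge, after rescaling, to a point of depth $t$. It lies in the support of the limit by Lemma \ref{compact}, so $c_1=-t$.

We claim that $u_j(x_j)/d_j\to a$. If $d_j\to0$, this is (B) with $r_j=d_j$. Otherwise let $d_j\to d>0$ and $x_j\to x$. The supports of $u_j$ converge locally to $\{x_n\ge0\}$, so $d=x_n$, and $u_j(x_j)\to U(x)=da$. This proves the claim, and hence (i).

The claim also shows that $d_j/r_j\to\infty$ implies $|b_j|\to\infty$. So for any $r_j\to0$ either (A) or (B) applies, and $w_j(x_j)/r_j\to t\in[0,\infty]$. In both cases the rescaled sets $\Omega_j$ converge locally in measure to $\{y_n>-t\}$. In both cases the limit of $(u_j)_{x_j,r_j}-b_j$ equals $My$ on $\{y_n\ge-t\}$, and this set contains all limits of rescaled points of $G_j$. This rules out a failure of (iii) at radii $r_j\to0$, and a failure of (ii) with $r_j=|x_j-y_j|\to0$.

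If $r_j$ stays away from zero, then (ii) and (iii) follow from $\chi_{\Omega_j}\to\chi_{\{x_n>0\}}$ and $\sup_{G_j}|u_j-M_jx|\to0$. \qed

\medskip
We now introduce hodograph variables. Fix a small $\kappa_0>0$. Call $\psi:\overline{\R^n_+}\to\R^N$ \emph{admissible} if its Lipschitz constant is at most $\kappa_0$ and $\psi^2,\dots,\psi^N$ vanish on $\{y_n=0\}$. Then
$$X_\psi(y)=y-|a|^{-1}\psi^1(y)e_n$$
is a bi-Lipschitz map of $\overline{\R^n_+}$ onto the region above a Lipschitz graph. Define
$$u^\psi(X_\psi(y))=MX_\psi(y)+\psi(y)=\big(|a|y_n,\psi^2(y),\dots,\psi^N(y)\big),$$
and $u^\psi=0$ elsewhere. This map is Lipschitz, and $\{u^\psi\neq0\}=X_\psi(\R^n_+)$. On that set, $\nabla u^\psi-M=\nabla\psi\,(\nabla X_\psi)^{-1}$. Hence, for measurable $L\subset\R^n_+$,
\begin{equation}\label{hodo}
\int_{X_\psi(L)}f_M(\nabla u^\psi)=\int_Lg(\nabla\psi),\qquad g(\Xi)=\tfrac12\A\Xi:\Xi+O(|\Xi|^3),
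\end{equation}
where $g$ is smooth and $g(\Xi)\asymp|\Xi|^2$ for $|\Xi|\le\kappa_0$. We fix $\kappa$ much smaller than $\kappa_0$, and we take $\delta$ from Lemma \ref{good}.

For the rest of the section, $u_j$ are minimizers in $B_8$, in coordinates normalized for $(a_j,e_n)\to(a,e_n)$, such that
\begin{equation}\label{seq}
u_j\to U\text{ in }L^p(B_8),\qquad\E_{M_j}(u_j,B_8)\le16^n\epsilon_j^2,\qquad0<\epsilon_j\to0 .
\end{equation}

\begin{lem}\label{approx}
For large $j$ there are admissible maps $\psi_j$ and sets $F_j\subset B_2$ such that $\psi_j$ has Lipschitz constant at most $\kappa_0/2$, $\|\psi_j\|_\infty\to0$, the map $\hat u_j=u^{\psi_j}$ equals $u_j$ almost everywhere in $B_2\setminus F_j$, and
\begin{equation}\label{bad}
\int_{F_j}(1+|\nabla u_j|^p)\le C\epsilon_j^2 .
\end{equation}
\end{lem}
\pf We mostly drop the index $j$. By (ii), the map $Y(x)=(x',w(x))$ is bi-Lipschitz on $G$. Define $\psi(Y(x))=u(x)-Mx$ for $x\in G$, and set $\psi^2=\dots=\psi^N=0$ on $\{y_n=0\}$. By (i) and (ii), each component is $C\kappa$-Lipschitz where it is defined. We extend each component to $\overline{\R^n_+}$ without increasing its Lipschitz constant or its supremum norm. By (\ref{point}) and Lemma \ref{compact}, $\|\psi_j\|_\infty\to0$. For $x\in G$ we have $X_\psi(Y(x))=x$, so $\hat u=u$ on $G$.

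Let $\hat\Omega=\{\hat u\neq0\}$, $\hat w=\hat u^1/|a|$ and $F=B_2\cap(\Omega\cup\hat\Omega)\setminus G$. The weak type estimate for the maximal function gives $|E|\le C\epsilon^2$ for $E=\Omega\cap B_3\setminus G$. It remains to bound the measure of $B_2\cap\hat\Omega\setminus\Omega$.

Let $x\in B_2\cap\hat\Omega$ be a point where $\Omega$ has density zero, and let $\rho=\operatorname{dist}(x,G)$. For large $j$ we have $\rho<1/3$, because $x_n\ge-\|\psi\|_\infty/|a|$ and $|B_3^+\setminus G_j|\to0$. Also $\rho>0$. Otherwise we could apply (iii) at points $y\in G$ tending to $x$, for which $w(y)\to\hat w(x)>0$. This would give $|B_r(x)\setminus\Omega|\le\kappa r^n$ for all small $r$, which is false.

Choose $y\in G$ with $|x-y|<2\rho$. The function $\hat w-x_n$ is $C\kappa$-Lipschitz on $\hat\Omega$, and $\hat w(x)>0$. Hence $y_n-w(y)<x_n+C\kappa\rho$. Now (iii) in $B_{3\rho}(y)$ shows that $\Omega$ fills at least a quarter of $B_\rho(x)$. This ball does not meet $G$, so the maximal function of $\chi_E$ is at least $1/4$ at $x$.

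The weak type estimate now gives $|F|\le C\epsilon^2$. Finally, (\ref{bad}) follows from $|\nabla u|^p\le C(1+\chi_\Omega f_M(\nabla u))$. \qed

\begin{prop}\label{strong}
Assume (\ref{seq}). There are a subsequence and a solution $v$ of the linearized problem in $B_1^+$, with $\|\nabla v\|_{L^2}\le C$, such that
\begin{equation}\label{weak}
\epsilon_j^{-1}\chi_{\Omega_j}(\nabla u_j-M_j)\rightharpoonup\chi_{B_1^+}\nabla v\quad\text{weakly in }L^1(B_1),
\end{equation}
and, for all but countably many $s\in(0,1)$,
\begin{equation}\label{energy}
\epsilon_j^{-2}\E_{M_j}(u_j,B_s)\to\frac12\int_{B_s^+}\A\nabla v:\nabla v .
\end{equation}
\end{prop}
\pf \emph{Step 1: weak convergence.} By (\ref{hodo}) and Lemma \ref{approx},
$$\int_{B_{3/2}^+}|\nabla\psi_j|^2\le C\,\E_{M_j}(\hat u_j,B_2)\le C\epsilon_j^2 .$$
Let $c_j=(t_j,0,\dots,0)$, where $t_j\to0$ is the mean of $\psi_j^1$ over $B_{3/2}^+$. Then $v_j=(\psi_j-c_j)/\epsilon_j$ is bounded in $H^1(B_{3/2}^+)$. A subsequence converges weakly in $H^1$, and strongly in $L^2$, to some $v\in\X$.

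The maps $X_{\psi_j}$ tend uniformly to the identity, and $\nabla X_{\psi_j}=I+O(|\nabla\psi_j|)$. A change of variables therefore gives (\ref{weak}) for $\hat u_j$ in place of $u_j$, even weakly in $L^2$. By (\ref{bad}), the two sequences differ by $O(\epsilon_j)$ in $L^1$. This proves (\ref{weak}).

\emph{Step 2: lower bound.} Let $P(x)$ be a bounded matrix field. By convexity,
$$f_{M_j}(\xi)\ge f_{M_j}(M_j+\epsilon_jP)+\big(Df(M_j+\epsilon_jP)-Df(M_j)\big):(\xi-M_j-\epsilon_jP).$$
Take $\xi=\nabla u_j$, integrate over $\Omega_j\cap B_s$ and use (\ref{weak}). Letting $P\to\nabla v$ in $L^2$ afterwards, we obtain
\begin{equation}\label{lower}
\liminf\epsilon_j^{-2}\E_{M_j}(u_j,B_s)\ge\frac12\int_{B_s^+}\A\nabla v:\nabla v .
\end{equation}

\emph{Step 3: upper bound.} We may assume that the bounded measures
$$\mu_j=\Big(\epsilon_j^{-2}\chi_{F_j}(1+|\nabla u_j|^p)+\chi_{B_{3/2}^+}|\nabla v_j|^2\Big)dx$$
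converge to a measure $\mu$. Let $s<1$ satisfy $\mu(\partial B_s)=0$. Let $\tilde v\in\X$ equal $v$ outside $B_s$, and let $\varphi\in\X$ be smooth up to the boundary. For small $\sigma>0$ put $T=B_{s+4\sigma}\setminus B_s$ and $T^+=T\cap\R^n_+$.

We build a competitor by two interpolations. The first is in the hodograph variables. With a cut-off function $\phi$ between $B_{s+\sigma}$ and $B_{s+2\sigma}$, put
$$\tilde\psi_j=(1-\phi)\psi_j+\phi\,(c_j+\epsilon_j\varphi).$$
Since $\|\psi_j\|_\infty\to0$, this map is admissible for large $j$. Moreover $\tilde u_j=u^{\tilde\psi_j}$ equals $\hat u_j$ outside $B_{s+3\sigma}$. By (\ref{hodo}),
\begin{align*}
\epsilon_j^{-2}\E_{M_j}(\tilde u_j,B_{s+3\sigma})\le{}&\frac12\int_{B_s^+}\A\nabla\varphi:\nabla\varphi+C\mu_j(T)\\
&+C\int_{T^+}\big(|\nabla\varphi|^2+\sigma^{-2}|v_j-\varphi|^2\big)+o(1).
\end{align*}

The second interpolation is in the original variables. With a cut-off function $\zeta$ between $B_{s+3\sigma}$ and $B_{s+4\sigma}$, put $u_j^*=\zeta\tilde u_j+(1-\zeta)u_j$. In $B_{s+4\sigma}\setminus B_{s+3\sigma}$ we have $u_j^*=u_j$ outside $F_j$. On the part of $F_j$ in this annulus, the excess density of $u_j^*$ is at most
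$$C\big(1+|\nabla u_j|^p+\sigma^{-p}|u_j-\hat u_j|^p\big).$$
The difference $u_j-\hat u_j$ vanishes in $B_2\setminus F_j$. So the Sobolev-Poincar\'e and H\"older inequalities give, for some $\gamma>0$,
$$\int_{B_2}|u_j-\hat u_j|^p\le C|F_j|^\gamma\int_{F_j}(1+|\nabla u_j|^p)=o(\epsilon_j^2).$$

We now use that $u_j$ minimizes $\E_{M_j}$ in $B_{s+4\sigma}$, and we cancel the common part of the two excesses. This gives
$$\epsilon_j^{-2}\E_{M_j}(u_j,B_s)\le\epsilon_j^{-2}\E_{M_j}(\tilde u_j,B_{s+3\sigma})+C\mu_j(T)+o(1).$$
Let $j\to\infty$, then $\varphi\to\tilde v$ in $H^1$, and finally $\sigma\to0$. Since $\tilde v=v$ on $T^+$ and $\mu(\partial B_s)=0$, all the error terms disappear:
$$\limsup\epsilon_j^{-2}\E_{M_j}(u_j,B_s)\le\frac12\int_{B_s^+}\A\nabla\tilde v:\nabla\tilde v .$$
Together with (\ref{lower}), this shows that $v$ minimizes the quadratic energy in $\X$. So it solves the linearized problem. The choice $\tilde v=v$ gives (\ref{energy}). \qed

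\section{Almost everywhere regularity.}\label{s7}

\begin{definition}
A minimizer $u$ in $B_r(x)$ is \emph{$\epsilon$-flat at $x$ on scale $r$}, with respect to $(a,\nu)\in\P$, if
$$x\in\Gamma,\qquad u=0\text{ in }B_{r/4}(x-r\nu/2),\qquad\E_M(u,B_r(x))\le\epsilon^2r^n .$$
\end{definition}

\begin{lem}\label{flatlim}
Let $u_j$ be $\epsilon_j$-flat at $0$ on scale $1$ with respect to $(a_j,\nu_j)\to(a,\nu)$, and let $\epsilon_j\to0$. Then $u_j\to U$ in $L^p(B_{3/4})$.
\end{lem}
\pf Take $\nu=e_n$. By Poincar\'e's inequality, $u_j$ is bounded in $W^{1,p}(B_1)$. Any limit has zero excess and vanishes in $B_{1/4}(-e_n/2)$. By (\ref{zero}), it equals $a(x_n-c)_+$ in $B_{3/4}$ for some $c$. Since $0\in\Gamma_{u_j}$, Lemmas \ref{compact} and \ref{strip} force $c=0$. \qed

\begin{prop}\label{decay}
There are $\theta\le1/4$, $\epsilon_0>0$ and $C_0$ with the following property. Let $0<\epsilon\le\epsilon_0$, and let $u$ be $\epsilon$-flat at $x$ on scale $r$ with respect to $(a,\nu)$. Then $u$ is $\epsilon/2$-flat at $x$ on scale $\theta r$, with respect to a pair $(a',\nu')$ satisfying
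$$|a'-a|+|\nu'-\nu|\le C_0\epsilon .$$
\end{prop}
\pf The constants $\theta<1/64$ and $C_0$ are determined below. Suppose that the statement fails for $u_j$ with $\epsilon_j\to0$. We may take $x=0$, $r=16$ and normalized coordinates. By Lemma \ref{flatlim}, (\ref{seq}) holds. Let $v$ be given by Proposition \ref{strong}, and let $P=\nabla v(0)=b\otimes e_n+a\otimes\tau$ as in Lemma \ref{lin}.

The rank one matrix $(a_j+\epsilon_jb)\otimes(e_n+\epsilon_j\tau)$ equals $M_j+\epsilon_jP+o(\epsilon_j)$. Since $D\Theta(M):P=\A P:M=0$, the value of $\Theta$ at this matrix is $1+o(\epsilon_j)$. The radial derivative of $\Theta$ at $M$ is $\A M:M>0$. So, after multiplying the matrix by a factor $1+o(\epsilon_j)$, we obtain $(a_j',\nu_j')\in\P$ with
$$M_j'=M_j+\epsilon_jP+o(\epsilon_j),\qquad|a_j'-a_j|+|\nu_j'-e_n|\le C_0\epsilon_j .$$
Here $C_0$ is universal, because $|P|\le C$.

Choose $s\in(16\theta,32\theta)$ for which (\ref{energy}) holds. We insert (\ref{weak}) and (\ref{energy}) into the identity
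$$f_{M'}(\xi)=f_M(\xi)-(Df(M')-Df(M)):(\xi-M)+f_{M'}(M).$$
With Lemma \ref{lin} this gives
$$\epsilon_j^{-2}\E_{M_j'}(u_j,B_s)\to\frac12\int_{B_s^+}\A(\nabla v-P):(\nabla v-P)\le C\theta^2(16\theta)^n .$$
Fix $\theta$ so that $C\theta^2\le1/8$. Then the required bound on the excess holds on scale $16\theta$ for large $j$. By Lemma \ref{strip}, $u_j$ also vanishes in $B_{4\theta}(-8\theta\nu_j')$. This is a contradiction. \qed

\begin{cor}\label{epsreg}
There is $\epsilon_*>0$ with the following property. If $u$ is a minimizer in $B_1$ and $\|u-U\|_{L^p(B_1)}\le\epsilon_*$ for a half-space solution $U$, then every point of $\Gamma\cap B_{1/2}$ is regular.
\end{cor}
\pf Use normalized coordinates, and fix a small $\epsilon$. If $\epsilon_*$ is small enough, Lemmas \ref{compact} and \ref{strip} show that $u$ is $\epsilon$-flat on scale $1/4$ at each $x\in\Gamma\cap B_{1/2}$, with respect to $(a,e_n)$.

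By Proposition \ref{decay}, $u$ is $2^{-k}\epsilon$-flat at $x$ on scale $r_k=\theta^k/4$, with respect to pairs whose increments are at most $C_02^{-k}\epsilon$. Let $M(x)$ be the limit of the corresponding matrices, and define $\alpha\le1/2$ by $\theta^\alpha=1/2$. Then $|M(x)-M|\le C\epsilon$, and (\ref{V}) gives
\begin{equation}\label{camp}
\int_{\Omega\cap B_r(x)}|V(\nabla u)-V(M(x))|^2\le C\epsilon^2r^{n+2\alpha}\quad\text{for }r\le\tfrac14 .
\end{equation}

\emph{The free boundary is Lipschitz.} Apply Lemmas \ref{flatlim} and \ref{strip} on each scale $r_k$, in the annulus $r_{k+1}/2\le|y-x|\le r_k/2$. If $\epsilon$ is small, we find the following for $y\in B_{1/8}(x)\setminus\{x\}$. When $y_n-x_n\le-|y-x|/2$, the map $u$ vanishes near $y$. When $y_n-x_n\ge|y-x|/2$, it is continuous and non-zero near $y$.

A segment from the lower cone to the upper cone must meet $\Gamma$. So, near each of its points in $B_{1/2}$, the set $\Gamma$ is a Lipschitz graph. Below it $u=0$. Above it $u$ is non-zero, and hence $f$-harmonic.

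\emph{The gradient is H\"older continuous.} Let $y$ lie at vertical distance $d$ above $x\in\Gamma$. The ball $B_{d/2}(y)$ lies above the graph, so (\ref{camp}) and (\ref{int}) give $\Phi(u;y,s)\le C\epsilon^2s^{2\alpha}$ for $s\le d/2$. For $s>d/2$ we use (\ref{camp}) in $B_{3s}(x)$. By Campanato's criterion, $\nabla u$ is $C^{0,\alpha}$ up to $\Gamma$, with $|\nabla u-M|\le C\epsilon$ and $\nabla u(x)=M(x)$ on $\Gamma$. In particular $\Theta(\nabla u)=1$ on $\Gamma$. Since $u^1=0$ and $\partial_nu^1>0$ there, $\Gamma$ is $C^{1,\alpha}$.

\emph{Higher regularity.} Near a point of $\Gamma$, the map $x\mapsto(x',w(x))$ is now a $C^{1,\alpha}$ change of variables. So $u=u^\psi$ locally, with $\psi\in C^{1,\alpha}$ up to $\{y_n=0\}$ and $|\nabla\psi|\le C\epsilon$. By (\ref{hodo}), $\psi$ is a critical point of $\int g(\nabla\psi)$ in $\X$, and $D^2g(\nabla\psi)$ is uniformly positive definite.

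Tangential difference quotients of $\psi$ therefore solve a coercive linear system with $C^{0,\alpha}$ coefficients. The boundary condition is the conormal one for the first component and the Dirichlet one for the others. The Schauder estimates \cite{ADN} bound these quotients in $C^{1,\alpha}$, and the system then gives $\partial_n^2\psi\in C^{0,\alpha}$. Repeating the argument gives $\psi\in C^\infty$. \qed

\medskip
The last ingredient is a truncation argument, which is known for $f=|\xi|^2$ \cite{MTV}.

\begin{lem}\label{perimeter}
If $f(\xi)$ is unchanged when any row of $\xi$ changes sign, then $\Omega$ has locally finite perimeter.
\end{lem}
\pf A diagonal matrix $\Lambda$ with entries in $[0,1]$ is a convex combination of diagonal matrices with entries $\pm1$. So $f(\Lambda\xi)\le f(\xi)$.

Let $B\Subset B'\Subset D$ be balls, and let $\phi$ be a cut-off function between them. Let $T_\epsilon$ truncate each component to $[-\epsilon,\epsilon]$, and put $v=u-\phi\,T_\epsilon(u)$. Then
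$$\nabla v=\Lambda(x)\nabla u-T_\epsilon(u)\otimes\nabla\phi,$$
with $\Lambda(x)$ as above. Thus $f(\nabla v)\le f(\nabla u)+C_\phi\,\epsilon(1+|\nabla u|^{p-1})$. Moreover $\{v\neq0\}\subset\Omega$, and $v=0$ on the set $L_\epsilon=B\cap\{0<|u|_\infty<\epsilon\}$, where $|u|_\infty=\max_i|u^i|$. Minimality gives
$$\int_{L_\epsilon}|\nabla u|\le C\int_{L_\epsilon}\big(f(\nabla u)+1\big)\le C_{u,\phi}\,\epsilon .$$
So the functions $\min(|u|_\infty/\epsilon,1)$ are bounded in $W^{1,1}(B)$. They converge to $\chi_\Omega$ as $\epsilon\to0$. \qed

\begin{thm}\label{main}
Let $u$ be a minimizer of $J$.
\begin{enumerate}
\item $\H^{n-1}(\Gamma^*\setminus\Reg)=0$.
\item If $f$ is a quadratic form or $f=|\xi|^p$, then $\Gamma^*=\Reg$.
\item Suppose that $f(\xi)$ is unchanged when any row of $\xi$ changes sign. Then $\Omega$ has locally finite perimeter, $\Reg$ is dense in $\Gamma$, and $\Omega$ has density one at $\H^{n-1}$-almost every point of $\Gamma\setminus\Reg$.
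\end{enumerate}
\end{thm}
\pf Suppose that 1 fails. Then there is a piece $K$ such that $S=(K\cap\Gamma^*)\setminus\Reg$ has positive measure. Let $\pi$ be the orthogonal projection onto $\nu^\perp$, where $\nu$ is the vector in (\ref{piece}). By Lemma \ref{growth} we can choose $x\in S$ that satisfies (\ref{liminf}) and such that $\pi(S)$ has density one at $\pi(x)$.

Let $u^0=\lim u_{x,r_j}$ be a blow-up. Then $\{u^0\neq0\}$ is a half-ball. It is bounded by a hyperplane $\Pi$ whose normal is within $C\eta$ of $\nu$. Proposition \ref{oneD} gives $y\in\Pi\cap B_{1/2}$, a radius $t<1/4$ and a half-space solution $U$ with $\|u^0_{y,t}-U\|_{L^p(B_1)}<\epsilon_*$. The same inequality holds for $u_{x,r_j}$ in place of $u^0$ when $j$ is large. By Corollary \ref{epsreg},
\begin{equation}\label{pore}
\frac{S-x}{r_j}\cap B_{t/2}(y)=\emptyset\quad\text{for large }j .
\end{equation}

On the other hand, the choice of $x$ gives points $y_j\in(S-x)/r_j$ with $\pi(y_j)\to\pi(y)$. Since $K$ lies in a graph with small slope, a subsequence converges to some $\bar y\in B_1$. Passing to the limit in (\ref{piece}) shows that $\{u^0\neq0\}$ has density strictly between $0$ and $1$ at $\bar y$. So $\bar y\in\Pi$. As $\pi$ is injective on $\Pi$, we get $\bar y=y$. This contradicts (\ref{pore}) and proves 1.

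Part 2 follows from Proposition \ref{every} and Corollary \ref{epsreg}.

In the situation of part 3, $\Omega$ has locally finite perimeter by Lemma \ref{perimeter}. By the theorems of De Giorgi and Federer \cite[Theorems 3.59 and 3.61]{AFP}, $\H^{n-1}$-almost every point either belongs to $\Gamma^*$ or is a point where $\Omega$ has density $0$ or $1$. Density $0$ does not occur on $\Gamma$, by Lemma \ref{nondeg}. So the assertion about $\Gamma\setminus\Reg$ follows from 1.

Finally, by the relative isoperimetric inequality, $\Gamma^*$ has positive $\H^{n-1}$-measure in every small ball centered on $\Gamma$. By 1, each such ball contains regular points. \qed

\end{document}
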